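\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[centering]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\bE}{\bar{\mathcal E}}
\newcommand{\cA}{\mathcal A}
\newcommand{\hG}{\widehat G}
\newcommand{\Op}{O_{\prec}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title{The localization length of the $H^{2|2}$ model on $\Z^2$ at large coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the localization length of the $H^{2|2}$ model on $\Z^2$ to leading exponential order. For every $0<s<1/2$, the fractional moments $\E[G(x,y)^s]$ of the zero-energy Green function decay on the scale $\exp(2\pi W+O(W^{1-c}))$ as the edge weight $W$ tends to infinity. The main ingredient is the one-loop law for the mean effective conductance: with pinning $h$, it equals $W-\frac1{4\pi}\log\frac1h+O(W^{1-c})$ for all $e^{-4\pi W}\le h\le1$.
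\end{abstract}

\maketitle

\section{Introduction}

Zirnbauer \cite{Zir} proposed the $H^{2|2}$ model as a simplified description of the Anderson transition. It is localized at small coupling \cite{DS}, and has a quasi-diffusive phase in dimension three and higher \cite{DSZ}. It is the mixing measure of the vertex-reinforced jump process \cite{ST}, and can be described by a random Schr\"odinger operator \cite{STZ,SZ}.

On $\Z^2$, with constant edge weight $W$, polynomial decay was obtained in \cite{Sab,KP}. Wang and Zeng \cite{WZ} recently proved exponential decay of the fractional moments of the Green function for every $W>0$. The next question is the size of the localization length $\xi$. Following the constants in their proof gives $\xi\le\exp(C_sW\log W)$. We know of no earlier lower bound of exponential order. Perturbation theory for the $O(N)$ model \cite{Pol,BZ}, continued formally to $N=1$ and inverse temperature $-W$, predicts $\xi\asymp We^{2\pi W}$. For the $O(4)$ model the corresponding asymptotics are the subject of the preprints \cite{OAI}, which we do not use.

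We prove that $\log\xi=2\pi W+O(W^{1-c})$. This gives matching upper and lower bounds with the predicted constant. We do not obtain the predicted prefactor $W$: our error term is much larger than $\log W$.

The mean effective conductance comes from \cite{WZ}, where the suggestion is attributed to Poudevigne, and our last section uses several results of that paper. Elimination of vertices was studied as a renormalization flow in \cite{DMR}. Our gradual version is related to the Brownian interpolation of \cite{SZ20}, see also \cite{Sab26}, and its analysis resembles that of randomized Gaussian elimination \cite{KS}. Homogenizing one range of scales at a time follows the idea of \cite{ABK}. Allowing one bad region at each step is the device of multiscale analysis \cite{FS}.

Section~2 states the results. Section~3 collects identities on finite graphs. Section~4 bounds the conductance lost under elimination. Sections~5 and~6 prove the lower and upper bounds on the conductance, and Section~7 deduces the localization length.

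\section{Definitions, main results, and proof overview}

Let $A$ be finite, $w$ a symmetric nonnegative matrix on $A$, and $\eta\in[0,\infty)^A$. With $H=2\operatorname{diag}(\beta)-w$, the formula
\begin{equation}\label{law}
\mathbf P_A^{w,\eta}(d\beta)=\mathbf 1_{H>0}\Bigl(\frac2\pi\Bigr)^{|A|/2}
e^{-\frac12\langle1,H1\rangle-\frac12\langle\eta,H^{-1}\eta\rangle+\langle\eta,1\rangle}\frac{d\beta}{\sqrt{\det H}}
\end{equation}
defines a probability measure \cite[Lemma 4]{SZ}. Give the edges of $\Z^2$ weight $W$. For finite $\Lambda\subset\Z^2$, let $\eta_\Lambda(x)$ be the total weight of the edges from $x$ to $\Lambda^c$. The laws $\mathbf P_\Lambda^{W,\eta_\Lambda}$ are consistent, and $G$ denotes the increasing limit of the matrices $H^{-1}$ as $\Lambda\uparrow\Z^2$. It is also the almost sure limit of the Green functions with wired boundary \cite[Section 2]{WZ}.

\begin{theo}\label{main}
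There is an absolute constant $c>0$ with the following property. Let $0<s<1/2$ and $W\ge W_0(s)$, and set $\xi_\pm=\exp(2\pi W\pm W^{1-c})$. There are $c_{W,s}>0$ and $C_s<\infty$ such that, for all $x,y\in\Z^2$,
\[
c_{W,s}\,e^{-|x-y|_1/\xi_-}\le\E[G(x,y)^s]\le C_s\,e^{-|x-y|_1/\xi_+}.
\]
\end{theo}

The constant $2\pi$ comes from the decrease of the conductance with the scale. Let $\Lambda$ be a square of side $L=\lceil W^3e^{2\pi W}\rceil$. For $h>0$, sample $\beta\sim\mathbf P_\Lambda^{W,\eta_\Lambda+h}$, and put $U=H^{-1}(\eta_\Lambda+h)$ on $\Lambda$ and $U=1$ outside. Define
\[
\Sigma(h)=\frac1{|\Lambda|}\E\min_{\varphi}\Bigl[\sum_{\{x,y\}}WU_xU_y(x_1-y_1+\varphi_x-\varphi_y)^2+h\sum_{x\in\Lambda}U_x\varphi_x^2\Bigr].
\]
The first sum is over edges meeting $\Lambda$, and $\varphi$ vanishes outside $\Lambda$.

\begin{theo}\label{run}
There is an absolute constant $c>0$ such that, for large $W$ and uniformly in $e^{-4\pi W}\le h\le1$,
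\[
\Sigma(h)=W-\frac1{4\pi}\log\frac1h+O(W^{1-c}).
\]
\end{theo}

\subsection{Proof overview}
Integrating out the lattice in the presence of the pinning $h$ gives another $H^{2|2}$ model, with random weights. If the conductance is $\kappa$, these weights should be close to the kernel of $h^2(h-\kappa\Delta)^{-1}$. Decreasing $h$ amounts to eliminating a fraction of every vertex. While the weights have this shape, the conductance decreases at rate at most $\frac1{4\pi}+o(1)$ in $\log(1/h)$, by Lemmas~\ref{loss} and~\ref{rate}.

Proposition~\ref{step} shows that the shape is reproduced when $h$ is divided by a large power of $W$. After each step we lower the weights slightly, to restore a finite range of dependence. By monotonicity, iteration gives a lower bound for the original model.

For the upper bound, $\Sigma'(h)$ is the mean square of the minimizer $\varphi$. A Ward identity gives the covariance of $\varphi$ with $U$, and Cauchy--Schwarz then yields $h\Sigma'(h)\ge\frac1{4\pi}-o(1)$. Once $\Sigma\le CW^{1-c}$, the argument of \cite{WZ} needs only $o(W)$ further dyadic scales.

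Throughout, $W$ is large, and $c,C$ are positive absolute constants that may change from line to line.

\section{The $H^{2|2}$-model on finite graphs}

\subsection{Elimination of vertices}
A \emph{network} is a symmetric nonnegative matrix $w$ on a finite set $V$. Write
\[
d_x=\sum_yw(x,y),\qquad \cE_w(f)=\frac12\sum_{x,y}w(x,y)|f(x)-f(y)|^2.
\]
Let $V=A\sqcup B$, and ignore components that do not meet $B$. To \emph{eliminate} $A$, set $\eta=w_{AB}1$, sample $\beta\sim\mathbf P_A^{w,\eta}$, and form
\[
\hG=H^{-1},\qquad U=\hG\eta,\qquad \check w=w_{BB}+w_{BA}\hG w_{AB}.
\]
Diagonal entries of $w_{AA}$ only shift $\beta$. The inverse Gaussian law $\mathrm{IG}(1,a)$ has mean $1$ and variance $1/a$. We use the following facts from \cite[Lemmas 4 and 5]{SZ}; see also \cite[Proposition 4 and Corollary 5]{WZ}.
\begin{itemize}
\item[(E1)] For $A'\subset A$, the law of $\beta_{A'}$ is the one used to eliminate $A'$ alone. Eliminating $A'$ and then $A\setminus A'$ gives the same law for $\check w$.
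\item[(E2)] The restrictions of $\beta$ to disjoint sets joined by no edge are independent.
\item[(E3)] Eliminating a vertex $x$ with $w(x,x)=0$ adds $Tw(y,x)w(x,y')/d_x$ to $w(y,y')$, where $T=d_x/(2\beta_x)\sim\mathrm{IG}(1,d_x)$.
\item[(E4)] Given $\beta_{A\setminus\{x\}}$, we have $U_x\sim\mathrm{IG}(1,\check\eta_x)$ for some $\check\eta_x\ge\eta_x$, and $\hG(x,x)=U_x/\check\eta_x$.
\end{itemize}
For $f:B\to\mathbb C$, the quantity $\cE_{\check w}(f)$ is the least energy of an extension of $f$ for the conductances $w(x,y)U_xU_y$, where $U=1$ on $B$. The minimizer is $F=(\hG w_{AB}f)/U$, and $F(x)$ depends only on $\beta_{A\setminus\{x\}}$. Set $M(w;B,f)=\E\,\cE_{\check w}(f)$.

\begin{lemm}\label{mono}
If $B\subset B'$ and $f'$ extends $f$, then $M(w;B,f)\le M(w;B',f')$. In particular $M(w;B,f)\le\cE_w(f')$ when $B'=V$. Moreover, $M$ is nondecreasing in every weight, and
\begin{equation}\label{dM}
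\frac{\partial M}{\partial w(x,a)}=\E|F(x)-f(a)|^2\qquad(x\in A,\ a\in B).
\end{equation}
\end{lemm}

\begin{proof}
By (E3), eliminating one vertex gives on average the star--mesh transform, which minimizes the energy over the value at that vertex. Iterating and using (E1) gives the first assertion.

Let $w'$ be the result of eliminating $A\setminus\{x\}$. The law of $\beta_{A\setminus\{x\}}$ does not involve $w(x,a)$. Conditionally on it, the mean energy is $\min_t\sum_{b\in B}w'(x,b)|t-f(b)|^2$ plus a term independent of $w(x,a)$. This gives \eqref{dM}.

For edges inside $A$, we may assume $0\le f\le1$. Put $\lambda=w_{AB}f$. Up to terms independent of $w_{AA}$, $M$ equals $\E\langle\lambda,\hG(\eta-\lambda)\rangle$. This is the mean effective conductance between two terminals attached with weights $\lambda$ and $\eta-\lambda$. It is nondecreasing in each weight by \cite[proof of Lemma 10]{WZ}.
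\end{proof}

\begin{lemm}
For $x,y\in A$ and $\lambda\in\mathbb R^A$, we have $\Cov(U_x,U_y)=\E\hG(x,y)$ and
\begin{gather}
\E[F(x)(U_y-1)]=\E[\hG(x,y)(F(y)-F(x))],\label{ward}\\
\E\exp\bigl(\langle\lambda,U-1\rangle-\tfrac12\langle\lambda,\hG\lambda\rangle\bigr)\le1.\label{expo}
\end{gather}
\end{lemm}

\begin{proof}
Let $\E'$ denote expectation given $\beta_{A\setminus\{x\}}$. Under this conditioning, $U_yF(y)$ is an affine function of $U_x$, with slope $F(x)\hG(x,y)/\hG(x,x)$. By (E4),
\[
\E'[(U_x-1)U_yF(y)]=\E'[F(x)\hG(x,y)].
\]
The case $f=1$ gives the covariance. Multiply that case by $F(x)$, and subtract its expectation from the expectation of the identity with $x$ and $y$ exchanged. Since $\E[F(x)U_x]=\E F(x)$, we get \eqref{ward}.

The left side of \eqref{expo} is the total mass of \eqref{law} with $\eta$ replaced by $\eta-\lambda$. This mass is at most one for every real vector $\eta$, by induction on $|A|$. Indeed, take the Schur complement at $x$, and put $t=H_{xx}$ and $r=\eta_x+\sum_{y\in A\setminus\{x\}}w(x,y)$. The density factors into one of the same form on $A\setminus\{x\}$ and $(2\pi t)^{-1/2}e^{-(t-r)^2/(2t)}dt$. The latter has integral $e^{r-|r|}\le1$.
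\end{proof}

\subsection{Twins and leaves}
Let $z\in(0,1]^V$ and $\theta=1-z$. Split each vertex $x$ into two \emph{twins} of fractions $z_x$ and $\theta_x$. The weight between a twin of $x$ and a twin of $y$ is $w(x,y)$ times the product of their fractions. Eliminating the second twins gives a random network $w^z$ on $V$.

Suppose that $w$ has zero diagonal, and put $\sigma_x=\theta_x^2/(2\beta_x)$. Expansion in paths gives
\begin{equation}\label{paths}
w^z=z\sum_{n\ge0}w(\sigma w)^nz,\qquad \theta U=\sum_{n\ge1}(\sigma w)^nz.
\end{equation}
Cutting the eliminated twin of $x$ into two pieces replaces $\sigma_x$ by a sum $\sigma'_x+\sigma''_x$. This does not change the law of $\sigma$. To see it, eliminate the two pieces first. By (E2) and (E3), $d_x^2\sigma_x'$ and $d_x^2\sigma_x''$ are independent increments of an inverse Gaussian subordinator, of total length $\theta_xd_x$, and the remaining network depends only on their sum. Consequently:
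\begin{itemize}
\item[(T1)] $(w^z)^{z'}$ has the law of $w^{zz'}$.
\item[(T2)] For constant $z$, the fields $(z+\theta U)/z$ can be coupled so as to increase when $z$ decreases.
\end{itemize}

On the torus $(\Z/N\Z)^2$ with weight $W$, attach a leaf to every site by an edge of weight $h$. Eliminating the sites gives the network $w^{(h)}=h^2\hG$ on the leaves. Using instead two leaves, of weights $zh$ and $\theta h$, gives its twin splitting. Hence, by (E1),
\begin{equation}\label{leaves}
(w^{(h)})^z\text{ has the law of }w^{(zh)}.
\end{equation}
The function $\gamma_h(x)=h\E\hG(0,x)$ is a symmetric probability distribution. The mean energy per site of $e^{ik\cdot x}$ in $w^{(h)}$ is
\[
m_h(k)=h(1-\hat\gamma_h(k)).
\]

\section{Effective conductance estimates}

\subsection{The energy lost under elimination}
Fix $f:V\to\mathbb C$ with $|f|\le1$, and $0<\tau<1$. Split each vertex into a \emph{fixed} twin of fraction $\tau$ and a \emph{free} twin, and let $\cE$ be the energy of this network. Let $\Phi(w,\tau)$ be the least energy of a function equal to $f$ on the fixed twins, and let $F$ be the minimizer. Expanding around $f$ gives
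\begin{equation}\label{Phi}
\Phi(w,\tau)=\cE_w(f)-\sup_v\Bigl[2\operatorname{Re}\cE_w(f,v)-\cE_w(v)-\frac\tau{1-\tau}\sum_xd_x|v(x)|^2\Bigr].
\end{equation}
Let $\Cov_x$ be the covariance under the law of a neighbour of $x$ in the twin network, chosen proportionally to the weights. Define
\[
\Xi_x(w,\tau)=\sup_v\frac{|\Cov_x(F,v)|^2}{\cE(v)},
\]
where $v$ vanishes on the fixed twins.

\begin{lemm}\label{loss}
Let $w$ have zero diagonal and $0<\tau<z<1$. If $d^t$ denotes the degrees of $w^t$, then
\[
\Phi(w,\tau)-\E\Phi(w^z,\tau/z)\le\int_z^1\E\sum_xd_x^t\min\{1,\Xi_x(w^t,\tau/t)\}\,\frac{dt}t.
\]
\end{lemm}

\begin{proof}
Allow $t$ to depend on the vertex. In $w^t$, eliminate a piece of the free twin of $x$, of fraction $\varepsilon$. Its degree is $D=\varepsilon d^t_x+O(\varepsilon^2)$. By (E3), the new energy is $\cE_T=\cE_0+TD\Var$. Here $\cE_0$ is the energy with the piece deleted, $\Var$ refers to the law of its neighbour, and $T\sim\mathrm{IG}(1,D)$.

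Let $\Phi_T$ be the minimum of $\cE_T$. The case $T=1$ is the star--mesh transform, so $\Phi_1$ is the old minimum and is attained at $F$. For $v$ vanishing on the fixed twins,
\[
\cE_T(F+v)=\Phi_1+(T-1)D\bigl(\Var F+2\operatorname{Re}\Cov(F,v)\bigr)+\cE_T(v).
\]
Since $\cE_T\ge\cE_0$, $\E T=1$ and $\E(T-1)^2=1/D$,
\[
\Phi_1-\E\Phi_T\le D\sup_v|\Cov(F,v)|^2/\cE_0(v).
\]
Also $\Phi_T\ge\Phi_0\ge\Phi_1-D$, because minimizers have modulus at most one.

After division by $\varepsilon$, the smaller of the two bounds tends to $d^t_x\min\{1,\Xi_x\}$. Its expectation is jointly continuous in $\varepsilon\ge0$ and $t$. Using (T1), sum along a staircase path in $[z,1]^V$ that approaches the diagonal.
\end{proof}

\subsection{Comparison with the continuum}
Set $K=\log^4W$. We write $X\prec Y$, or $X=\Op(Y)$, if $|X|\le K^CY$. Let $j$ be the kernel of $(1-\Delta)^{-1}$ on $\mathbb R^2$. It is radial, with a logarithmic singularity and exponential decay, and
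\[
\hat j(k)=\frac1{1+|k|^2},\qquad\int j=1,\qquad\frac12\int j(x)\,x\otimes x\,dx=I.
\]
We work on flat tori of side $S\in[W^{10},W^{500}]$, and periodize such kernels without comment. Squares are parallel to the axes.

Place masses $\nu_x$ at the vertices, and let $p$ be a symmetric nonnegative kernel. We write $\nu p\nu$ for the network $\nu_xp(x,y)\nu_y$. Vertices of mass zero are always ignored. For $W^{-1}\le\delta\le2W^{-0.01}$, the pair $(\nu,p)$ is \emph{$\delta$-close} if:
\begin{itemize}
\item $\nu(B)=|B|(1+\Op(\delta))$ for every square $B$ of side $\delta$;
\item $p\prec1$, and $p(x,y)=j(x-y)+\Op(\delta)$ for $|x-y|\ge\delta$;
\item $p(x,y)\le e^{-K}$ for $|x-y|\ge K^3$.
\end{itemize}

Let $B_\zeta$ be the square of side $\delta$ centred at $\zeta$. We \emph{lift} the network to the pairs $(x,\zeta)$ with $x\in B_\zeta$, by spreading the mass $\nu_x$ uniformly over $\zeta$. This is a twin splitting, so it does not change the solution of a linear problem with lifted data. The measure $\mathsf m=\nu_x\,d\zeta/\nu(B_\zeta)$ differs from the spread mass by a factor $1+\Op(\delta)$, and its $\zeta$-marginal is Lebesgue measure. Norms below are in $L^2(\mathsf m)$. If $v_0(\zeta)$ is the average of $v$ over the fibre at $\zeta$, put
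\[
\bE(v)=\frac12\iint j(\zeta-\zeta')|v-v'|^2\,d\mathsf m\,d\mathsf m'=\langle v_0,v_0-j*v_0\rangle+\|v-v_0\|^2.
\]
With $g=j*v_0$, we have $\|v-g\|^2+\|\nabla g\|^2\le2\bE(v)$. The Poincar\'e inequality and the logarithmic growth of $j$ therefore give
\begin{equation}\label{sob}
\inf_a\int_{B(x,r)}|v-a|^2d\mathsf m\le Cr^2\bE(v),\qquad\int_{B(x,1)}|v|^2d\mathsf m\prec\bE(v)+\tau\|v\|^2,
\end{equation}
for $r\ge1$ and $\tau\ge S^{-2}$.

\begin{lemm}\label{comp}
If $(\nu,p)$ is $\delta$-close, then for all functions $u,v$ on the lift,
\[
|\cE_{\nu p\nu}(u,v)-\bE(u,v)|\prec\delta\,\bE(u)^{1/2}\bE(v)^{1/2}.
\]
\end{lemm}

\begin{proof}
Relative to $\mathsf m\otimes\mathsf m$, the lifted network has kernel $j+e$, where
\[
\sup_{(x,\zeta)}\int|e|\,(1+|\zeta-\zeta'|^2)\,d\mathsf m'\prec\delta.
\]
It suffices to bound the energy of $v$ for the kernel $|e|$. The part $v-g$ contributes $\Op(\delta\|v-g\|^2)$. For $g$, use
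\[
|g(\zeta)-g(\zeta')|\le C|\zeta-\zeta'|\bigl(\mathcal M|\nabla g|(\zeta)+\mathcal M|\nabla g|(\zeta')\bigr),
\]
where the Hardy--Littlewood maximal operator $\mathcal M$ is bounded on $L^2$.
\end{proof}

In $\Phi$ and $\Xi$ we now take $f(x)=e^{iqx_1}/(2\pi)$ with $q=2\pi/S$. We call $(\tau,S)$ \emph{admissible} if $\tau\le W^{-10}$ and $W^{10}\tau^{-1/2}\le S\le W^{500}$.

\begin{lemm}\label{rate}
Let $(\nu,p)$ be $\delta$-close, $w=\kappa\,\nu p\nu$, and $(\tau,S)$ admissible. Then $\cE_w(f)=\kappa(1+\Op(\delta))$, the supremum in \eqref{Phi} is $\Op(\kappa\delta^2)$, and
\[
\sum_xd_x\Xi_x(w,\tau)\le\frac1{4\pi}+\Op(\delta).
\]
\end{lemm}

\begin{proof}
The lift of $f$ differs from $\bar f=e^{iq\zeta_1}/(2\pi)$ by $O(q\delta)$. Moreover, $\bE(\bar f)=1+O(q^2)$ and $|\bE(\bar f,v)|\le CW^{-10}\sqrt\tau\|v\|$. Lemma~\ref{comp} gives the first two assertions. In particular, $\cE(F-f)\prec\kappa\delta^2$.

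By \eqref{sob}, $\Var_xv\prec\cE(v)/\kappa$ when $v$ vanishes on the fixed twins. Since $\sum_xd_x\Var_x(F-f)\le2\cE(F-f)$, replacing $F$ by $f$ changes $(\sum_xd_x\Xi_x)^{1/2}$ by $\Op(\delta)$.

Now $\Cov_x(f,v)$ is $1-\tau$ times the covariance under $w(x,\cdot)/d_x$, while $\cE(v)\ge(1-\tau)^2\cE_w(v)$. The lift of $w(x,\cdot)/d_x$ has density $j(\zeta-x)$, up to an error of $L^2$ norm $\Op(\delta)$ on $B(x,2K^3)$ and a negligible tail. By \eqref{sob}, the covariance under this law has modulus at most
\[
\frac q{2\pi}\Bigl(\Bigl|\int(\zeta-x)_1\,j(\zeta-x)\,v\,d\mathsf m\Bigr|+\Op(\delta)\bE(v)^{1/2}\Bigr).
\]
By Cauchy--Schwarz in Fourier space, the square of the integral is at most $\bE(v)$ times a Riemann sum, accurate to $\Op(1/S)$, for
\[
\int\frac{|\partial_1\hat j(k)|^2}{1-\hat j(k)}\frac{d^2k}{(2\pi)^2}=\frac1{4\pi}\int_0^\infty\frac{2\,dt}{(1+t)^3}=\frac1{4\pi}.
\]
Finally, $\sum_xd_x=\kappa S^2(1+\Op(\delta))$ and $qS=2\pi$.
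\end{proof}

\section{Lower bound on the mean conductance}

\subsection{The class of networks}
The lattice tori in this section have side a power of two.

\begin{defi}
Let $h,\kappa,\epsilon>0$, and measure distances in units of $\ell=\sqrt{\kappa/h}$. A \emph{state} with these parameters is a random network $w=\kappa\,\mu p\mu$, given on every lattice torus of side at least $K^2\ell$, with the following properties.
\begin{itemize}
\item[(S1)] The kernel $p$ has zero diagonal, $p(x,y)\le K\mathbf 1_{|x-y|\le K}$, and every unit disc has $\mu$-mass at most $K$.
\item[(S2)] The law of $(\mu,p)$ has the symmetries of the torus. Its restrictions to sets at distance greater than $10K$ are independent. Its law in a disc is the same on all tori that contain this disc enlarged by $10K$.
\item[(S3)] $\E d_x=h(1-\iota)$ with $0\le\iota\le W^{-1}$.
\item[(S4)] Each unit disc contains a defect with probability at most $e^{-K}$.
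\end{itemize}
A \emph{defect} is the centre of a square $B$ of side in $[\epsilon,2\epsilon]$ with $|\mu(B)/|B|-1|>\epsilon$, or a vertex $x$ such that $|p(x,y)-j(x-y)|>\epsilon$ for some vertex $y$ with $|x-y|\ge\epsilon$.
\end{defi}

In the next two subsections, $w$ is a state with
\begin{equation}\label{range}
W^{0.99}\le\kappa\le2W,\quad W^{-0.4}\le\epsilon\le W^{-0.01},\quad\iota\le W^{-2},\quad\ell\ge1.
\end{equation}
We fix $z\in[W^{-400},W^{-200}]$ and put $\delta=\max\{2\epsilon,W^{-0.22}\}$.

\begin{prop}\label{step}
There is a state $w'\le w^z$ with parameters
\[
h'=zh,\qquad\kappa'=\kappa(1+\Op(\delta)),\qquad\epsilon'=\max\{\epsilon^{3/2},W^{-0.4}\},
\]
such that $\E\sum_y(w^z-w')(0,y)\le W^{-100}h'$.
\end{prop}

We analyse $w^t$, for $z\le t<1$, on a torus of side $S\in[W^{10}z^{-1/2},W^{500}]$. A \emph{cell} $Q$ is a square of the dyadic partition with side in $(1/2,1]$.

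By (S2) and (S4), outside an event of probability $W^Ce^{-2K}$ all defects are within distance $20K$ of each other. They then lie in a square $E$ of side between $50K$ and $60K$, made of cells, at distance at least $2K$ from its complement. We take $E=\varnothing$ if there is no defect, and write $aE$ for the concentric dilation of $E$. An event holds \emph{with overwhelming probability} if it fails with probability at most $W^Ce^{-K^2}$.

\subsection{The field after elimination}
Condition on a configuration with all defects in $E$. With $\theta=1-t$ and $U$ the field on the eliminated twins, put
\[
\nu=\theta U\mu,\qquad\bar\nu=t\mu+\nu,\qquad\pi_x=p(x,\cdot)\,\nu,
\]
and write $(p\mu)_x=\sum_yp(x,y)\mu_y$. Conjugating $H$ by $U$ gives $\kappa$ times the form
\[
\cA(v)=\cE_{\nu p\nu}(v)+t\sum_x\nu_x(p\mu)_x\,v(x)^2.
\]
This is the energy of the twin network with masses $\bar\nu$, when $v$ is set to zero on the kept twins. Thus
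\begin{equation}\label{wt}
w^t(x,y)=t^2\kappa\,\mu_x\mu_y\bigl[p(x,y)+\cA^{-1}(\pi_x,\pi_y)\bigr],
\end{equation}
where $\cA^{-1}$ is the inverse form on measures.

\begin{lemm}\label{field}
Fix $t$, and a function $|\chi|\le1$ supported in a cell outside $E$. With overwhelming probability, $|Q|/2\le\bar\nu(Q)\le2$ for all cells outside $E$, and
\begin{gather}
\sum_Q\int_Q|v-v_Q|^2d\bar\nu+\sum_{Q\sim Q'}|v_Q-v_{Q'}|^2+t\sum_Qv_Q^2\le C\cA(v),\label{poin}\\
\int\chi\,d(\nu-\theta\mu)\prec\kappa^{-1/2}\Bigl(\int\chi^2d\nu+W^{-1}\Bigr)^{1/2},\label{conc}\\
t\sum_{x\in4E}\nu_x(p\mu)_x\prec t+\kappa^{-1}.\label{kill}
\end{gather}
In \eqref{poin}, $v$ is arbitrary, $v_Q$ is its $\bar\nu$-average, and the sums are over cells outside $E$.
\end{lemm}

\begin{proof}
Suppose first that $\bar\nu(Q)\ge|Q|/4$ for all cells outside $E$. Two adjacent such cells have a third one at distance between $1/2$ and $4$ from both, and $p\ge c$ between cells at such distances. Keeping only these edges, including those to kept twins, gives \eqref{poin}.

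Extend $(v_Q)$ into $E$ by a neighbouring value, which costs a factor $\Op(1)$. The Green function of $t-\Delta$ on the square lattice is $O(\log(2/t))$, so $v_Q^2\prec\cA(v)$. Hence
\begin{equation}\label{loc}
\int_Qv^2d\nu\prec\bar\nu(Q)\cA(v).
\end{equation}
For $\lambda=\theta\chi\mu$, it follows that
\[
\langle\lambda,\hG\lambda\rangle=\kappa^{-1}\cA^{-1}(\chi\nu,\chi\nu)\prec\kappa^{-1}\bar\nu(Q)\int\chi^2d\nu.
\]
By \eqref{expo}, for every $a>0$,
\[
\mathbb P\bigl(|\langle\lambda,U-1\rangle|>K\sqrt{2a},\ \langle\lambda,\hG\lambda\rangle\le a\bigr)\le2e^{-K^2}.
\]
Use this for dyadic $a\in[W^{-3},e^{3K^2}]$. Larger values are excluded by Markov's inequality for $\bar\nu(Q)$. Taking $\chi=\mathbf 1_Q$ gives $\bar\nu(Q)=\mu(Q)(1+o(1))$, and then \eqref{conc} follows for general $\chi$.

The initial assumption holds for $t\ge1/2$. By (T2), the conclusion $\bar\nu(Q)\ge|Q|/2$ at $2t$ implies the assumption at $t$. Induction over $O(\log W)$ dyadic values removes it.

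Finally, take $\lambda=\eta\mathbf 1_{4E}$, where $\eta=t\theta d$. Then $\langle\lambda,\hG\lambda\rangle\le\langle\lambda,U\rangle$, so \eqref{expo} gives
\begin{equation}\label{tail}
\E e^{\langle\lambda,U\rangle/2}\le e^{\langle\lambda,1\rangle}.
\end{equation}
By (S1), $\langle\lambda,1\rangle\prec\kappa t$, and \eqref{kill} follows.
\end{proof}

Apply \eqref{conc} to squares with corners on a grid of mesh $W^{-1}$, and sandwich other squares between these. This gives $\nu(B)-\theta\mu(B)\prec\delta\kappa^{-1/2}$ for all squares of side $\delta$ away from $E$. Therefore, for $\theta\ge W^{-0.01}$, the pair $(\nu/\theta,p)$ satisfies the conditions of $\delta$-closeness away from $E$.

We also need an Agmon estimate. Let $x\notin4E$ and $g_x=\cA^{-1}\pi_x$. On the event of Lemma~\ref{field},
\begin{equation}\label{agmon}
\sum_{y\notin3E,\ |y-x|\ge r}\nu_y\,g_x(y)^2\prec t^{-1}e^{-cr\min\{\sqrt t,1/K\}}.
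\end{equation}
Indeed, let $\omega=\exp(a\operatorname{dist}(x,\cdot))$, where $a=c\min\{\sqrt t,1/K\}$ and $3E$ is collapsed to a point in computing the distance. Then
\[
\cA(\omega g_x)=\pi_x(\omega^2g_x)+\frac12\sum_{y,y'}\nu_yp(y,y')\nu_{y'}\,g_x(y)g_x(y')(\omega_y-\omega_{y'})^2.
\]
Only vertices outside $2E$ contribute to the sum. For these, $\sum_{y'}p(y,y')\nu_{y'}|y-y'|^2\le C$ and $(p\mu)_y\ge1/2$. For small $c$, the last term is thus at most $\frac12\cA(\omega g_x)$. By \eqref{loc}, the first is $\Op(\cA(\omega g_x)^{1/2})$. Hence $\cA(\omega g_x)\prec1$, which implies \eqref{agmon}.

\begin{lemm}\label{inter}
Suppose that $E=\varnothing$, and fix $t\in[z,1)$. With overwhelming probability, $\cA^{-1}(\pi_x,\pi_y)\le C\log W$ for all $x,y$, and the pair $(t\mu,\ p+\cA^{-1}(\pi_\cdot,\pi_\cdot))$ is $2W^{-0.01}$-close in units of $\ell/\sqrt t$.
\end{lemm}

\begin{proof}
Let $\theta\ge W^{-0.01}$, and lift $(\nu/\theta,p)$. By Lemma~\ref{comp}, $\cA$ equals $\theta^2\bE+t\theta\|\cdot\|^2$ up to a factor $1+\Op(\delta)$. The density of $\pi_x/\theta$ differs from $j(\cdot-x)$ by $\Op(\delta)$ in $L^2$. Since
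\[
\frac{\theta^2\hat j^2}{\theta^2(1-\hat j)+t\theta}=\frac1{t+|k|^2}-\frac1{1+|k|^2},
\]
we obtain from \eqref{sob}
\[
\cA^{-1}(\pi_x,\pi_y)=j(\sqrt t(x-y))-j(x-y)+\Op(\delta).
\]
The difference of the two kernels lies between $0$ and $\frac1{4\pi}\log(1/t)$, up to periodization.

If $\theta<W^{-0.01}$, this difference is $O(\theta)$. The second term of $\cA$ alone gives $\cA^{-1}(\pi_x,\pi_x)\prec\theta+\kappa^{-1/2}$, so the formula holds with error $\Op(W^{-0.01})$. In both cases \eqref{agmon} bounds the tail. The condition on $t\mu$ follows by tiling with squares of side in $[\epsilon,2\epsilon]$.
\end{proof}

\subsection{Proof of Proposition~\ref{step}}
We take $t=z$.

\emph{Step 1: the new state.} Put $\varsigma_x=\kappa\mu_x^2\sigma_x$, with $\sigma$ as in \eqref{paths}, and $\mathsf k(x,y)=\frac12p(x,y)(x-y)\otimes(x-y)$. Define
\[
Y_Q=\sum_{x\in Q}\sum_y\mathsf k(x,y)\bigl[\mu_x\mu_y+(\varsigma_x-\mu_x)(\varsigma_y-\mu_y)\bigr],
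\]
but replace it by $|Q|I$ if it differs from $|Q|I$ by more than $K^C\delta$, for a suitable large $C$. By (S2), (E1) and (E2), these matrices have range of dependence $O(K)$. By symmetry, $\E Y_Q=\alpha|Q|I$, with $\alpha=1+\Op(\delta)$. Set
\[
\kappa'=\alpha\kappa,\qquad b=\ell'/\ell=\sqrt{\alpha/z}.
\]

Let $\tilde w$ be the part of $w^z$ in \eqref{paths} that comes from paths with $n\ge1$ and diameter at most $Kb$. Put
\[
\mu'_x=\frac1{\kappa'}\sum_y\tilde w(x,y),\qquad
p'(x,y)=\mathbf 1_{x\ne y}\min\Bigl\{K,\frac{\tilde w(x,y)}{\kappa'\mu'_x\mu'_y}\Bigr\}.
\]
Next set $\mu'_x=0$ if $x$ is within $2\sqrt b$ of an old defect. After that, set $\mu'_x=0$ if the disc of radius $2b$ about $x$ has mass greater than $K$. The network $w'=\kappa'\mu'p'\mu'$ is at most $w^z$, and it satisfies (S1) and (S2) in the new units. It remains to prove (S4) and the bound on the lost weight, which implies (S3). By (S2), both may be checked on our torus.

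\emph{Step 2: averaged coefficients.} With overwhelming probability, for all cells outside $2E$,
\begin{equation}\label{coef}
\sum_{x\in Q}\sum_y\mathsf k(x,y)\nu_x\nu_y=Y_Q+\Op(\delta^2),\qquad
\sum_{x\in Q}\nu_x(p\mu)_x=\sum_{x\in Q}\frac{d_x}\kappa+\Op(\delta^2).
\end{equation}
To see this, write $\nu=\mu+(\nu-\mu)$. The terms linear in $\nu-\mu$ are $\Op(\kappa^{-1/2})$ by \eqref{conc}, and $\kappa^{-1/2}\le\delta^2$. For the quadratic term, \eqref{paths} gives $\nu_x=\varsigma_x(p\bar\nu)_x$, so $|\nu_x-\varsigma_x|\prec\delta\nu_x$. By closeness, summing $\mathsf k$ against $\nu-\mu$ in either variable gives $\Op(\delta)$, uniformly in the other variable. Replacing $\nu$ by $\varsigma$ in the quadratic term therefore costs $\Op(\delta^2)$. Closeness also shows that $Y_Q$ was not truncated.

The leading terms on the right of \eqref{coef} are $\Op(1)$ and have range of dependence $O(K)$. Split them into $O(K^2)$ independent families and apply Hoeffding's inequality. With overwhelming probability, their averages per unit area over all dyadic squares of side comparable to $\sqrt b$ are
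\begin{equation}\label{avg}
\alpha I+\Op(b^{-1/2})\quad\text{and}\quad1-\iota+\Op(b^{-1/2}).
\end{equation}

\emph{Step 3: the Green function.} Let $x$ be at distance at least $\sqrt b$ from $4E$, and let $V_x=1+\Op(\delta)$ be the mass of $\pi_x$. The function $\bar u_x=\alpha^{-1}j((\cdot-x)/b)$ satisfies
\begin{equation}\label{exact}
(z-\alpha\Delta)\bar u_x=\delta_x,\qquad\bar u_x-j*\bar u_x+b^{-2}j*\bar u_x=\alpha^{-1}j(\cdot-x).
\end{equation}
Let $u_x$ be its restriction to the vertices, with two changes. It is truncated within distance $\delta$ of $x$. It is also modified on $4E$ so as to be constant on $3E$, with gradient $O(b^{-1/2})$. We claim that, for every $v$,
\begin{equation}\label{resid}
\pi_x(v)/V_x-\cA(u_x,v)\prec\delta\,\cA(v)^{1/2}.
\end{equation}

Lift the network and remove the points with $\zeta\in2E$. Fill $2E$ with Lebesgue measure, joined to all points by the kernel $j$ truncated at distance $K$. Extend $v$ into $2E$ by its average on a neighbouring cell. By \eqref{poin}, the extension satisfies $\bE(v)+z\|v\|^2\prec\cA(v)$. Since $u_x$ is constant on $3E$, filling does not change the gradient term of $\cA(u_x,v)$. By \eqref{kill} and Cauchy--Schwarz, it changes the other term by $\Op(\kappa^{-1/2}\cA(v)^{1/2})$.

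The proof of Lemma~\ref{comp} applies to the filled network. In $L^2$, the lift of $u_x$ is within $\Op(\delta)$ of $\bar u_x$, and the density of $\pi_x/V_x$ is within $\Op(\delta)$ of $j(\cdot-x)$. Also $\bE(\bar u_x)+z\|\bar u_x\|^2\prec1$ and $\|\bar u_x-j*\bar u_x\|\prec1$. Thus \eqref{resid} follows from \eqref{sob} and the second identity in \eqref{exact}.

For two such vertices $x,y$, pair the two residuals in \eqref{resid} using $\cA^{-1}$. This gives
\begin{equation}\label{second}
\frac{\cA^{-1}(\pi_x,\pi_y)}{V_xV_y}=\frac{\pi_x(u_y)}{V_x}+\frac{\pi_y(u_x)}{V_y}-\cA(u_x,u_y)+\Op(\delta^2).
\end{equation}
Suppose that $|x-y|\ge b/W$. Each of the first two terms is then $\bar u_y(x)+\Op(W/b)$.

For the third, use $|\nabla\bar u_x|\le C/r$ and $|\nabla^2\bar u_x|\le C/r^2$ at distance $r$ from $x$. The discs of radius $C\sqrt b$ about $x$ and $y$ contribute $\Op(W/\sqrt b)$. The region $4E$ contributes $\Op(1/\kappa)$, by \eqref{kill}. Elsewhere, Taylor expand $u_x$ and $u_y$ and insert \eqref{coef}. Then freeze $\bar u_x,\bar u_y$ and their gradients on squares of side comparable to $\sqrt b$, at cost $\Op(W/\sqrt b)$, and insert \eqref{avg}. Since $\int(|\nabla\bar u_x||\nabla\bar u_y|+z\bar u_x\bar u_y)\prec1$, we obtain
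\[
\cA(u_x,u_y)=\int\bigl(\alpha\nabla\bar u_x\cdot\nabla\bar u_y+z\bar u_x\bar u_y\bigr)+\Op(\delta^2).
\]
The integral is $\bar u_y(x)$, by \eqref{exact}. Consequently
\begin{equation}\label{green}
\alpha\,\frac{\cA^{-1}(\pi_x,\pi_y)}{V_xV_y}=j\Bigl(\frac{x-y}b\Bigr)+\Op(\delta^2).
\end{equation}

\emph{Step 4: conclusion.} A path from $x$ of diameter greater than $Kb$ visits a vertex $y'\notin3E$ with $|y'-x|\ge Kb/4$. Sum over the position of this visit. Such paths contribute to $\cA^{-1}(\pi_x,\pi_y)$ at most
\[
\sum_{y'}\nu_{y'}(p\bar\nu)_{y'}\,g_x(y')g_y(y'),
\]
which is $O(e^{-cK})$ by \eqref{agmon}. The same bound holds with $g_y$ replaced by $z\sum_y\mu_yg_y=1$. By \eqref{wt}, before the deletions,
\[
\mu'_x=b^{-2}\mu_xV_x\bigl(1+O(e^{-cK})\bigr).
\]
Together with \eqref{green}, this gives $p'(x,y)=j((x-y)/b)+\Op(\delta^2)$ for retained vertices with $|x-y|\ge b/W$.

Let $B$ be a square of side at least $\epsilon'b$. By symmetry of $p$, the sum of $\mu_xV_x$ over the retained vertices of $B$ equals the sum of $\nu_x(p\mu)_x$ over them, up to boundary terms. The deleted region has area $O(b)$. Hence \eqref{coef} and \eqref{avg} give $\mu'(B)=b^{-2}|B|(1+\Op(\delta^2))$. In particular, the second deletion rule is not triggered.

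Since $K^C\delta^2\le\epsilon'$, the new state has no defect. The total probability of failure is $W^C(e^{-2K}+e^{-K^2})\le e^{-K}$, which proves (S4).

Finally, consider the event that $E=\varnothing$ and all the estimates hold. No vertex is deleted, and the cap $K$ is inactive by Lemma~\ref{inter}. We lose only the term $n=0$, the long paths and the diagonal. These are a fraction $\Op(z)$ of the total weight. The complementary event has probability at most $W^Ce^{-K}$. The total weight of $w^z$ has second moment at most $W^C$, by \eqref{tail} with $\lambda=\eta$. This proves the bound on the lost weight. \qed

\subsection{Iteration}
The error in $\kappa'$ above is too large to be summed over the steps. We follow instead the mean of $\Phi$, which is almost independent of $\tau$ and $S$.

\begin{lemm}\label{anum}
For each state with $W^{-0.4}\le\epsilon\le W^{-0.01}$, there is a number $a=\kappa(1+\Op(\epsilon))$ such that $\E\Phi(w,\tau)=a+\Op(\kappa\epsilon^3)$ for all admissible $(\tau,S)$.
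\end{lemm}

\begin{proof}
By (S1) and (S4), configurations with a defect contribute negligibly to all the expectations below. By Taylor expansion and (S2), $\E\,\cE_w(f)$ is independent of $S$ up to $\Op(\kappa q^2)$.

Lift $(\mu,p)$ at scale $\delta=2\epsilon$. Let $\bar L$ be the operator of $\bE$, and let $r$ be the density of the functional $v\mapsto\cE_w(f,v)/\kappa$. If there is no defect, Lemmas~\ref{comp} and~\ref{rate} show that the supremum in \eqref{Phi} is
\[
\kappa\langle r,(\bar L+\tau)^{-1}r\rangle+\Op(\kappa\epsilon^3).
\]
We have $r=iq\bar f\varrho+\Op(q^2)$, where
\[
\varrho(x,\zeta)=\frac{\mu(B_\zeta)}{\delta^2}\sum_yp(x,y)\mu_y(x-y)_1.
\]
The remainder contributes $\Op(q/\sqrt\tau)=\Op(W^{-10})$ to the inner product.

By antisymmetry, the fibre average $\varrho_0$ has integral zero. Its covariance function $\Gamma$, averaged over translations, therefore has integral zero. It is $\Op(1)$, is supported in a disc of radius $O(K)$, and does not depend on $S$.

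The operator $(\bar L+\tau)^{-1}$ is $(1+\tau)^{-1}$ times the identity, plus a convolution acting on fibre averages. In $L^1$ of that disc, the convolution kernel is $-\frac1{2\pi}\log|\zeta|$, plus a constant of size $\Op(1)$, plus $\Op(\tau)$. Since $\int\Gamma=0$,
\[
\E\langle r,(\bar L+\tau)^{-1}r\rangle=S^{-2}\E\|\varrho\|^2-\frac1{2\pi}\int\Gamma(\zeta)\log|\zeta|\,d\zeta+\Op(W^{-10}).
\]
The first two terms do not depend on $(\tau,S)$. The size of $a$ follows from Lemma~\ref{rate}.
\end{proof}

Define
\[
\kappa_-(h)=W-\frac1{4\pi}\log\frac1h-W^{0.995},\qquad\ell_h=\sqrt{\kappa_-(h)/h}.
\]

\begin{prop}\label{lower}
Suppose that $h\le W^{-5000}$ and $\kappa_-(h)\ge W^{0.995}$. On all sufficiently large tori of side a power of two,
\[
\hat\gamma_h(k)\le\frac1{1+\ell_h^2|k|^2}+W^{-0.03}\qquad\text{for }\ell_h|k|\le W^{0.05}.
\]
\end{prop}

\begin{proof}
Start from $w^{(h_*)}$ with $h_*=W^{0.9}$, expanded in lattice paths. Put $r=4W+h_*+W^{0.6}$. By (E1) and (E3), $\mathbb P(2\beta_x>r)\le Ce^{-cW^{0.2}}$. Replace each factor $1/(2\beta_x)$ by $1/r$ if $2\beta_x\le r$, and by zero otherwise. Keep only paths with distinct endpoints and diameter at most $\frac12KW^{0.05}$. This gives $w_0\le w^{(h_*)}$.

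Away from the exceptional sites, the off-diagonal entries of $w_0$ are those of
\[
h_*^2(h_*+W^{0.6}-W\Delta_{\Z^2})^{-1},
\]
up to $e^{-cK}$. By the local central limit theorem, $(\ell^{-2}-\Delta_{\Z^2})^{-1}(0,x)=j(x/\ell)+O(1/|x|)$. Hence $w_0$ is a state with
\[
\kappa_0=W,\quad\epsilon_0=W^{-0.01},\quad\mu_x=\ell_0^{-2},\quad h_0=\E d_x=h_*(1+O(W^{-0.04})).
\]

Write $h/h_*=z_0\cdots z_{n-1}$ with $z_i\in[W^{-400},W^{-200}]$, so that $10\le n\le W$. Construct $w_1,\dots,w_n$ by Proposition~\ref{step}; we check \eqref{range} inductively below. By Lemma~\ref{mono}, (T1) and \eqref{leaves}, for every function $f$,
\begin{equation}\label{dom}
\E\,\cE_{w_i}(f)\le\E\,\cE_{w^{(h_*z_0\cdots z_{i-1})}}(f).
\end{equation}

Let $a_i$ be the number given by Lemma~\ref{anum} for $w_i$. Apply Lemma~\ref{loss} to $w_i$, with $\tau=z_iW^{-10}$ and $S$ comparable to $W^{20}z_i^{-1/2}$. The parameters remain admissible for every $w_i^t$, in its own units. By Lemmas~\ref{inter} and~\ref{rate}, the integrand is at most $\frac1{4\pi}+\Op(W^{-0.01})$. On the exceptional event we use the bound $\sum_xd^t_x$, whose second moment is at most $W^C$.

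Since minimizers have modulus at most one, replacing $w_i^{z_i}$ by $w_{i+1}$ lowers $\Phi$ by at most twice the lost weight. In mean, this is at most $W^{-50}$. Therefore
\[
a_{i+1}\ge a_i-\frac1{4\pi}\log\frac1{z_i}-\Op(W^{-0.01}+W\epsilon_i^3).
\]
We have $\epsilon_i=W^{-0.4}$ for $i\ge10$. Summing gives
\[
\kappa_i\ge W-\frac1{4\pi}\log\frac{h_0}{h_i}-\Op(W^{0.99})\ge\kappa_-(h).
\]
By \eqref{dom} and Lemma~\ref{mono}, the mean of $\Phi$ is at most $W$, so $\kappa_i\le2W$. Also $\iota_i\le iW^{-100}$. Thus \eqref{range} holds at every step.

By (S1) and (S4), the mean energy per site of $e^{ik\cdot x}$ in $w_n$ is
\[
h_n\bigl[1-\hat j(\ell_nk)+\Op(\epsilon_n(1+\ell_n|k|))\bigr].
\]
Here $h_n=h(1+O(W^{-0.04}))$ and $\kappa_-(h)\le\kappa_n\le2W$. By \eqref{dom}, this energy is at most $m_h(k)$, which proves the proposition.
\end{proof}

\section{Upper bound on the mean conductance}

Return to the square $\Lambda$ of Theorem~\ref{run}, and let $e^{-4\pi W}\le h\le1$. Attach a leaf of weight $h$ to every site. Then $|\Lambda|\Sigma(h)$ is the quantity $M$ of Lemma~\ref{mono}, with data $x_1$ on the leaves and on the outer boundary. Thus $\Sigma$ is nondecreasing, $0\le\Sigma\le W+1$, and
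\[
\Sigma'(h)=\frac1{|\Lambda|}\sum_{x\in\Lambda}\E\varphi_x^2,\qquad\varphi_x=F(x)-x_1.
\]
With $\hG$ the Green function in $\Lambda$, set
\[
\gamma^\Lambda_h(y)=\frac h{|\Lambda|}\sum_x\E\hG(x,x+y).
\]
By (E1) and the path expansion, $\gamma^\Lambda_h\le\gamma_h$ on any large torus.

The missing mass of $\gamma_h^\Lambda$ is $M/(h|\Lambda|)$ for the data $1$ on the outer boundary and $0$ on the leaves. Use in Lemma~\ref{mono} an extension that decreases linearly over a distance $\sqrt{W/h}$. This bounds the missing mass by $C\sqrt{W/h}/L\le W^{-2}$. Hence $|\hat\gamma_h-\hat\gamma_h^\Lambda|\le W^{-2}$. Keeping only the energy between leaves in $\Sigma$ now gives
\begin{equation}\label{mom}
m_h(k)\le\Sigma(h)|k|^2+ChW^{-2}.
\end{equation}

\begin{lemm}\label{diff}
Let $h$ be as in Proposition~\ref{lower}, and $\rho=\max\{1,\Sigma(Wh)/\kappa_-(h)\}$. Then
\[
h\Sigma'(h)\ge\frac1{4\pi}-C(\rho-1)-CW^{-0.02}.
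\]
\end{lemm}

\begin{proof}
Write $\ell=\ell_h$. We first locate $\hat\gamma^\Lambda_h$. On the torus, with $f=e^{ik\cdot x}$, we have $\E F(0)=\E[U_0F(0)]=\hat\gamma_h(k)$. By \eqref{dM} and Jensen's inequality, $\partial_hm_h\ge(m_h/h)^2$. Thus $1/m_h-1/h$ is nonincreasing in $h$. Compare $h$ with $Wh$, and use \eqref{mom} at $Wh$. This gives
\[
\hat\gamma_h(u/\ell)\ge\frac1{1+\rho|u|^2}-\frac CW.
\]
Combine this with Proposition~\ref{lower} and let the size of the torus tend to infinity. We get
\begin{equation}\label{shape}
\Bigl|\hat\gamma_h^\Lambda(u/\ell)-\frac1{1+|u|^2}\Bigr|\le\frac{\rho-1}{1+|u|^2}+CW^{-0.03}\qquad(|u|<W^{0.05}).
\end{equation}

Let $\lambda$ be a real, rapidly decreasing function on $\Z^2$. Multiply \eqref{ward} by $\lambda(y-x)$ and sum over $x,y\in\Lambda$:
\[
\frac1h\sum_y\gamma_h^\Lambda(y)\lambda(y)y_1=\frac1{|\Lambda|}\sum_{x,y}\lambda(y-x)\,\E\bigl[\varphi_x(U_y-1)-\hG(x,y)(\varphi_y-\varphi_x)\bigr].
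\]
For the first term, use Cauchy--Schwarz and $\Cov(U_y,U_{y'})=\E\hG(y,y')$, and extend the sum of the variances to all $x\in\Z^2$. For the second, use $h\sum_y\hG(x,y)\le U_x$ and $\E[U_x|\varphi_x|]=\E|\varphi_x|$. The right side is then at most
\[
\Sigma'(h)^{1/2}\Bigl[\Bigl(\frac1h\int\hat\gamma_h^\Lambda\,|\hat\lambda|^2\frac{d^2k}{(2\pi)^2}\Bigr)^{1/2}+\frac{2\|\lambda\|_\infty}h\Bigr].
\]

Choose $\hat\lambda(k)=-ig(\ell k)$, where $g(u)$ is $u_1/(1+|u|^2)$ times a smooth radial cutoff at scale $R=W^{0.02}$. Then $\|\lambda\|_\infty\le CR\ell^{-2}$, and our inequality reads
\[
I_1\le(h\Sigma'(h))^{1/2}\bigl(I_2^{1/2}+CR\,\kappa_-(h)^{-1/2}\bigr),
\]
where $I_1$ and $I_2$ are the integrals of $\partial_1g$ and $g^2$ against $\hat\gamma_h^\Lambda(u/\ell)\,d^2u/(2\pi)^2$. By \eqref{shape} and
\[
\int\frac{u_1^2}{(1+|u|^2)^3}\frac{d^2u}{(2\pi)^2}=\frac1{16\pi},
\]
we have $I_1=\frac1{8\pi}$ and $I_2=\frac1{16\pi}$, up to errors $O(\rho-1+W^{-0.02})$. The lemma follows, since $(8\pi)^{-2}\cdot16\pi=\frac1{4\pi}$ and $\Sigma'\ge0$.
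\end{proof}

\begin{proof}[Proof of Theorem~\ref{run}]
For $h$ as in Proposition~\ref{lower}, use that proposition and \eqref{mom} with $\ell_h|k|$ comparable to $W^{-0.005}$. This gives $\Sigma(h)\ge\kappa_-(h)-CW^{0.99}$. Monotonicity extends the lower bound of the theorem to larger $h$, and positivity extends it to smaller $h$.

For the upper bound, put $y=\log(1/h)$ and
\[
X(y)=W^{0.995}+\sup_{h\le h'\le1}\bigl(\Sigma(h')-\kappa_-(h')\bigr)_+.
\]
For $y\le5000\log W$, we have $X\le3W^{0.995}$. For larger $y$, as long as $\kappa_-\ge W^{0.995}$, both $\rho-1$ and $W^{-0.02}$ are at most $CX/\kappa_-$. Lemma~\ref{diff} gives $X'\le CX/\kappa_-$ almost everywhere. Since $d\kappa_-/dy=-1/(4\pi)$,
\[
X\le CW^{0.995}(W/\kappa_-)^{C_1}
\]
for an absolute constant $C_1$. Choose $c>0$ with $0.995+C_1c<1-c$. Then $\Sigma\le\kappa_-+W^{1-c}$ as long as $\kappa_-\ge W^{1-c}$. For smaller $h$, monotonicity gives $\Sigma\le2W^{1-c}$.
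\end{proof}

\section{From the conductance to the localization length}

In this section constants may depend on $s$. We use $\E\hG(x,y)^s\le C_s$ from \cite[Lemma 7]{WZ}. We also use the theorem of Poudevigne \cite[Theorems 5 and 6]{Pou}: increasing the weights increases the mean of every concave function of $U_x$.

\subsection{Upper bound in Theorem~\ref{main}}
Consider the annulus $\{r+2\le|x|_1\le2r\}$, $r\ge32$, with constant weight $w$. Wire the two components of its complement to two terminals. Let $\mathcal C$ be the entry of $\check w$ between the terminals, and put
\[
M_r(w)=\E\,\mathcal C,\qquad Z_r(w)=\E\,\psi(\mathcal C),
\]
where $\psi(t)$ is the mean of $\sqrt T$ for $T\sim\mathrm{IG}(1,t)$. Let $\Psi_R$ be the field $U$ at the centre of the wired ball of radius $R$. The following statements are proved in \cite{WZ}.
\begin{itemize}
\item[(W1)] $Z_r\le CM_r^{1/4}$ (Lemma 8).
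\item[(W2)] $\E\Psi_{2^nr}^{1/2}\le\prod_{i<n}Z_{2^ir}$ (Section 6.1).
\item[(W3)] $M_r(w)^2\le72w(w+1)M_r'(w)\max_y\E U_y^{1/2}$, where $U$ is the field in the annulus and $5r/4-1\le|y|_1\le7r/4+1$ (Lemma 10 and the proof of Proposition 12).
\item[(W4)] If $C_sW^s[4+4(R+1)2^s]\,\E\Psi_R^s\le e^{-1}$, then $\E G(x,y)^s\le eC_se^{-|x-y|_1/(R+2)}$ (Sections 6.2 and 6.3).
\end{itemize}

Apply Theorem~\ref{run} with weight $W+1$ and the smallest allowed $h$, and let $L$ be the corresponding side. Put $\kappa_*=W^{1-c}$, and let $r_0$ be a power of two in $[WL,2WL]$. We claim that
\begin{equation}\label{ann}
M_r(w)\le C\kappa_*\qquad(r\ge r_0,\ w\le W+1).
\end{equation}

Take a smooth function $f$ equal to $1$ for $|x|_1\le1.1r$ and to $0$ for $|x|_1\ge1.9r$, with $|\nabla f|\le C/r$ and $|\nabla^2f|\le C/r^2$. By Lemma~\ref{mono}, prescribing $f$ on a grid of lines of mesh $L+1$ increases $M$. The energy then splits into the contributions of the squares and of the grid edges. The latter total $O(W/L)$.

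On each square, write $f$ as an affine function plus a remainder. By Lemma~\ref{mono}, Theorem~\ref{run} and the symmetry of the square, the affine part contributes at most $C\kappa_*L^2/r^2$. The remainder contributes at most $CWL^4/r^4$. Summing over $O(r^2/L^2)$ squares proves \eqref{ann}.

We have $\psi(t)<1$, $\psi(0+)=0$ and $\psi(t)=1-1/(8t)+O(t^{-2})$, so $\psi(t)\le1-c_1/(1+t)$ for some $c_1>0$. By Jensen's inequality, \eqref{ann} and (W2),
\[
\E\Psi_{2^ir_0}^{1/2}\le e^{-c_2i/\kappa_*}\qquad(w\le W+1).
\]
For $r=2^ir_0$ and $i\ge3$, the ball of radius $r/8$ about any $y$ in (W3) lies in the annulus. By monotonicity, $\E U_y^{1/2}\le\E\Psi_{r/8}^{1/2}$. Dividing (W3) by $M_r^2$ and integrating over $[W,W+1]$ gives
\[
M_{2^ir_0}(W)\le CW^2e^{-c_2i/\kappa_*}.
\]
For $i<3$ this follows from \eqref{ann}. Now (W1) and (W2) yield, at weight $W$,
\[
\log\E\Psi_{2^nr_0}^{1/2}\le Cn\log W-c_3n^2/\kappa_*.
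\]
Take $n=\lceil A_s\sqrt{W\kappa_*}\,\rceil$ with $A_s$ large, and $R=2^nr_0$. Since $\E\Psi_R^s\le(\E\Psi_R^{1/2})^{2s}$ and $\log R\le7W$, the hypothesis of (W4) holds. Finally, $\log(R+2)\le2\pi W+CW^{1-c/2}$. Decreasing $c$ gives the upper bound.

\subsection{Lower bound in Theorem~\ref{main}}
Choose $h$ with $\kappa_-(h)=W^{0.995}$. Then $\ell=\ell_h$ satisfies $\log\ell\ge2\pi W-CW^{0.995}$. By Proposition~\ref{lower} and the comparison of $\gamma_h^\Lambda$ with $\gamma_h$,
\[
\sum_y\gamma_h^\Lambda(y)\bigl(1-\cos(y_1/\ell)\bigr)\ge0.4.
\]
Hence $\gamma_h^\Lambda$ gives mass at least $0.1$ to $\{|y_1|\ge\ell/2\}$. There are therefore $x,y\in\Lambda$ with $y_1-x_1\ge\ell/2$ and $\E\hG(x,y)\ge e^{-CW}$. By (E4), $\E\hG(x,y)^2\le h^{-2}\E U_x^2\le2h^{-3}$. H\"older's inequality gives $\E\hG(x,y)^{s/3}\ge e^{-CW}$.

Let $\Pi$ be the rectangle of sites of $\Lambda$ strictly between the columns of $x$ and $y$, and let $\hG_\Pi$ be its Dirichlet Green function. Every path from $x$ to $y$ crosses $\Pi$, so
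\[
\hG(x,y)\le W^2\sum_{a,b}\hG(x,a-e_1)\,\hG_\Pi(a,b)\,\hG(b+e_1,y),
\]
where $a$ and $b$ range over the left and right sides of $\Pi$. Take moments of order $s/3$ and use H\"older's inequality. For some $a,b$, we get $\E\hG_\Pi(a,b)^s\ge e^{-CW}$.

The Laplace transform of $\mathbf P^{w,\eta}$ is that of $\mathbf P^{w,0}$ times $\exp(-\sum_v\eta_v(\sqrt{1+\lambda_v}-1))$ \cite[Lemma 4]{SZ}. Thus $\eta$ adds independent nonnegative variables to the potential, and the Green function of the free graph $\Pi$ stochastically dominates $\hG_\Pi$.

On any finite connected graph with $\eta=0$, the moment of order $s$ of the Green function between $a$ and $b$ equals $C_s\E U_b^s$, where $U$ is pinned at $a$ \cite[Lemma 7]{WZ}. On the free graph $\Pi$, we therefore have $\E U_b^s\ge e^{-CW}$, and likewise with $a$ and $b$ exchanged.

For a chain of graphs glued at single vertices, the moment $\E U^s$ between the two ends is the product of the moments of the pieces. This is \cite[Lemma 13]{WZ}, whose proof applies to any such chain. Join $\Pi$ to its mirror image by one edge at $b$. The resulting piece has its ends on one horizontal line, at distance at least $\ell/2$. It has diameter $O(L)$ and contributes a factor at least $e^{-CW}$.

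Any two sites $x,y$ are joined by a horizontal and a vertical segment. Place disjoint copies of this piece, rotated when necessary, along the two segments, with single edges between them. Leave $O(L)$ plain edges near the corner and the endpoints. By monotonicity, every large wired box satisfies
\[
\E\,G^{\mathrm{wired}}(x,y)^s\ge c_{W,s}\exp\bigl(-CW|x-y|_1/\ell\bigr).
\]
Moments of any order $s'\in(s,1/2)$ are uniformly bounded, so the inequality passes to $G$. Since $\ell/(CW)\ge\xi_-$ for $c<0.005$, Theorem~\ref{main} follows. \qed

\end{document}
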